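\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Chat}{\hat{\mathbb C}}
\newcommand{\T}{\mathbb T}
\newcommand{\MM}{\mathcal M}
\newcommand{\UU}{\mathcal U}
\newcommand{\KK}{\mathcal K}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}
\newcommand{\tl}{\tilde}
\newcommand{\la}{\lambda}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\md}{mod}
\newtheorem*{Main}{Main Theorem}
\newtheorem*{Corollary}{Corollary}
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Lem]{Definition}

\begin{document}

\title[Mating with postcritically finite quadratic polynomials]
{Mating with postcritically finite quadratic polynomials other than the basilica}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P\ne z^2-2$ be any hyperbolic or postcritically finite quadratic polynomial in a limb of the Mandelbrot set $\MM$. We show that, outside the conjugate limb and a closed nowhere dense subset of $\partial\MM$, every parameter in $\partial\MM$ with a locally connected Julia set is conformally mateable with $P$. The mating is unique when this parameter is non-renormalizable.
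\end{abstract}

\maketitle

\section{Introduction}

\subsection{The definition of mating}
Write $f_c(z)=z^2+c$. Let $P$ and $f_c$ be two polynomials of this form whose filled Julia sets $K_P$ and $K_c$ are connected and locally connected. Add a circle at infinity to each dynamical plane, and glue the two circles by $t\mapsto -t$. The result is an oriented sphere $S=S_c$ with a branched double covering $F=F_c$, the \emph{formal mating}.

For $t\in\T=\mathbb R/\mathbb Z$, the closed external ray of $f_c$ with angle $t$ and that of $P$ with angle $-t$ form an arc $\rho(t)\subset S$. We call it a \emph{long ray}; it has a $c$-end and a $P$-end. Two points belong to the same \emph{ray class} if they are equal or are joined by a finite chain of long rays.

A quadratic rational map $R$ is a \emph{conformal mating} of $P$ and $f_c$ if there is a continuous map $\phi:S\to\Chat$ of degree $+1$ such that $\phi\circ F=R\circ\phi$, the fibers of $\phi$ are the ray classes, and $\phi$ is holomorphic in the interiors of $K_P$ and $K_c$. This is the definition used in \cite{AY}, with the orientation made explicit.

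\subsection{Earlier work and the main result}
Polynomials in conjugate limbs of $\MM$ cannot be mated. By the theorem of Rees, Shishikura and Tan Lei \cite{Re1,Sh,Tan}, any two postcritically finite quadratics in non-conjugate limbs have a conformal mating. Ha\"{\i}ssinsky and Tan Lei \cite{HT} extended this to geometrically finite pairs.

Aspenberg and Yampolsky \cite{AY}, following a proposal of Luo, mated the basilica $z^2-1$ with every non-renormalizable quadratic outside the $1/2$-limb whose cycles are all repelling, and proved uniqueness. Dudko \cite{Du} treated infinitely renormalizable partners of the basilica and noted that his proofs apply to the rabbits. Yang \cite{Ya} treated Siegel partners of bounded type. These proofs use puzzles cut out by chains of touching Fatou components. A polynomial such as the airplane has no such chains, and a Misiurewicz polynomial has no bounded Fatou components at all. For a general postcritically finite $P$, the geometrically infinite partners obtained so far are special: see \cite{FZ} for Siegel polynomials of bounded type, and \cite{MT} for regluings of captures. Jung \cite{Ju} surveys the subject. He and Ventilari Sodr\'e \cite{So} also construct large families of topological matings.

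We remove the restriction on $P$.

\begin{Main}
Let $P\neq z^2-2$ be a hyperbolic or postcritically finite quadratic polynomial in a limb of $\MM$, and let $L$ be the conjugate limb. There is an open set $\UU\subset\C\sm L$, with $\UU\cap\partial\MM$ dense in $\partial\MM\sm L$, which has the following property.

If $c\in\UU\cap\MM$ and $K_c$ is locally connected, then $P$ and $f_c$ are conformally mateable. If in addition $f_c$ is non-renormalizable, then the mating is unique up to M\"obius conjugacy.
\end{Main}

The existence statement makes no assumption on the critical orbit of $f_c$. It covers all non-renormalizable parameters in $\UU\cap\MM$, however strongly recurrent. It also covers the neutral and infinitely renormalizable ones, provided that the mating is defined.

\begin{Corollary}
For a residual set of $c\in\partial\MM$, the polynomial $f_c$ has a unique conformal mating with every $P$ as above which is not in the limb conjugate to that of $c$.
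\end{Corollary}

The statement one would most like is $\UU\supset\MM\sm L$; compare \cite[Conjecture 2.4]{Ju}. We do not prove it. We also give no bound on the measure of the exceptional set, and we say nothing about $P=z^2-2$. For the basilica itself, \cite{AY,Du} have no exceptional set of this kind.

In place of chains of Fatou components we use a single small disk around a critical value of a postcritically finite mating. The points which never enter this disk form a connected set, and this set survives perturbation of both the polynomial and the rational map. Its complementary components are our puzzle pieces. A degree argument then finds a rational map with the puzzle of $f_c$.

Several ingredients are borrowed. The disk is a nice set in the sense of Rivera-Letelier \cite{RL}. Tableaux and parameter puzzles are due to Branner--Hubbard and Yoccoz \cite{BH,Hu,Mi}; see also \cite{Ly}. Rees \cite{Re2} constructed persistent Markov partitions, and the associated local parameter partitions, for quadratic rational maps with a periodic critical point. Our proof of uniqueness follows the method of \cite{PR,Ha} and uses a criterion of Ntalampekos \cite{N1}, which was applied to polynomials in \cite{GP}.

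\section{Basic properties of the initial mating}

Until \S\ref{sec:end} we assume that $P$ is postcritically finite. The standard facts about external rays and regulated arcs which we use can be found in \cite{DH1}. Distances are spherical.

\subsection{Admissible parameters}
We call $c_0\in\MM\sm L$ \emph{admissible} if the critical value of $f_{c_0}$ is the landing point of a ray with a dyadic angle $\theta_0$, and the $P$-end of $\rho(\theta_0)$ lies neither in the forward nor in the backward orbit of the critical point of $P$.

\begin{Lem}\label{dense}
Admissible parameters are dense in $\partial\MM\sm L$.
\end{Lem}

\begin{proof}
Since $P\ne z^2-2$, the rays of $P$ with angles $\pm1/4$ land at two distinct points. Both points map to $-\beta$ and then to the fixed point $\beta$, so at most one is on the critical orbit. Choose $s=\pm1/4$ so that the $P$-end of $\rho(s)$ is not. Then every angle whose orbit under doubling contains $s$ satisfies the condition on the $P$-end.

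Near any $c\in\partial\MM\sm\{-2,1/4\}$, the landing point $y(c)$ of the ray of $f_c$ with angle $s$ moves holomorphically. Suppose that the critical orbit missed $y(c)$ throughout a disk about $c$. Then it would also miss the two preimages of $y(c)$, and would form a normal family by Montel's Theorem. This is impossible on $\partial\MM$.
\end{proof}

It now suffices to prove the conclusions of the Main Theorem for all $c$ near a given admissible $c_0$. Fix such a $c_0$, and let $(R_0,\phi_0)$ be the conformal mating of $P$ and $f_{c_0}$. We normalize it so that the critical points of $P$ and $f_{c_0}$ go to $0$ and $\infty$, and $\phi_0(\rho(0))=1$. Put
\[
v=R_0(\infty)=\phi_0(\rho(\theta_0)).
\]
Only one ray lands at a $\beta$-fixed point. By admissibility, each $\rho(2^j\theta_0)$, $j\ge0$, is therefore a whole ray class, and contains no critical point. So an iterate of $R_0$ maps a neighborhood of $v$ conformally onto a neighborhood of the repelling fixed point $1$.

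\subsection{A nice disk}
Let $O$ be a small disk about $1$, with $v\notin\ol O$, which a branch $g$ of $R_0^{-1}$ contracts towards $1$.

Take the two rays at the fixed point $\alpha$ of $f_{c_0}$ which bound the sector containing $\beta$, and pull them back towards $\beta$. We obtain angles $t_-<0<t_+$, as small as we please, whose rays land at a common iterated preimage of $\alpha$. The long rays $\rho(t_\pm)$ and the regulated arc of $K_P$ between their $P$-ends form a Jordan curve $\gamma\subset S_{c_0}$. It separates $\rho(0)$ from $\rho(1/2)$.

The point $\beta\in K_P$ is not on the boundary of a bounded Fatou component: it would be on the boundaries of two of them, and so be a cut point. Hence the regulated arc shrinks to $\beta$ as $t_\pm\to0$. We fix $t_\pm$ so that $\phi_0(\gamma)\subset O$.

Let $T\subset K_P$ be the regulated tree spanned by the critical orbit of $P$ and the $P$-ends of the finitely many long rays $\rho(2^jt_\pm)$. Then $P(T)\subset T$, and every $P^{-n}(T)$ is a tree. Let $E$ be the union of $T$, these long rays, and the closures of the periodic bounded Fatou components of $P$. This set is compact and forward invariant, and contains $\gamma$. As $T$ contains the Hubbard tree, we have:
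\begin{equation}\label{absorb}
\text{every interior or biaccessible point of $K_P$ is eventually mapped into $E$.}
\end{equation}
The $P$-end of $\rho(\theta_0)$ is not one of the points spanning $T$, not a cut point, and not on the boundary of a bounded Fatou component. Thus $E$ misses the class $\rho(\theta_0)$, and $v\notin\phi_0(E)$.

\begin{Lem}\label{nice}
There are arbitrarily small Jordan domains $v\in W\Subset W^+$ such that $W^+$ is disjoint from $\phi_0(E)$, and from $R_0^j(\partial W\cup\{v\})$ for all $j\ge1$.
\end{Lem}

\begin{proof}
The map $\phi_0$ is \emph{monotone}, that is, its fibers are connected. Hence preimages of connected sets are connected. So the closed curve $\phi_0(\gamma)$ separates $1$ from $\phi_0(\rho(1/2))=-1$, and it contains a Jordan curve $\gamma'\subset O$ surrounding $1$.

Let $\partial W$ be the conformal pullback of $g^n(\gamma')$ to a neighborhood of $v$. Its forward iterates first follow those of $v$, then lie in $O$, and finally lie in $\phi_0(E)$. They therefore miss a disk $W^+\ni v$ which does not depend on large $n$. As $n\to\infty$, the domain $W$ shrinks to $v$.
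\end{proof}

Let $Z_0$ be the set of points whose $R_0$-orbits never meet $W$, and put $Z_1=R_0^{-1}(Z_0)\supset Z_0$. Note that $\phi_0(E)\subset Z_0$ and $v\in Z_1$.

\subsection{The family $R_\la$}
The maps $R(z)=M(z^2)$, where $M$ is a M\"obius transformation fixing $1$, form a complex surface. The orbit of $0$ under $R_0$ is finite, and its shortest relation $R^k(0)=R^l(0)$ is a single equation on this surface. Choose a non-constant holomorphic family $R_\la$ of solutions through $R_0$, and set $v_\la=R_\la(\infty)$.

\begin{Lem}\label{motion}
There are a disk $\Delta_0\ni0$ and a holomorphic motion $h_\la$ of $\Chat$, defined over a neighborhood of $\ol\Delta_0$, such that for $\la\in\ol\Delta_0$:
\begin{itemize}
\item[(a)] $R_\la\circ h_\la=h_\la\circ R_0$ on $Z_1$, $h_\la(0)=0$, and $h_\la(Z_1)=R_\la^{-1}(h_\la Z_0)$. If $0$ is periodic, then $h_\la$ is conformal near its cycle.
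\item[(b)] $v_\la\in h_\la(W)\Subset\C$, and $v_\la=h_\la(v)$ only for $\la=0$.
\item[(c)] For some $\delta>0$, all pullbacks of disks of radius $\delta$ along orbits in $h_\la(Z_0)\cap J(R_\la)$ have degree at most $2$.
\end{itemize}
\end{Lem}

\begin{proof}
If $0$ is not periodic, let $B$ be its orbit. Otherwise let $B$ be a small closed forward invariant neighborhood of its cycle. For small $\la$ the set $B$ has an equivariant holomorphic motion, given in the second case by B\"ottcher coordinates.

Since $R_0$ is subhyperbolic, pullbacks of small disks centered outside the interior of $B$ shrink uniformly. So for each $\varepsilon>0$ there are $\delta<\varepsilon$ and $N$ such that, for all these centers $y$,
\begin{equation}\label{shrink}
\begin{gathered}
\text{the components of $R_0^{-n}(D(y,2\delta))$ have diameter}\\
\text{less than $\varepsilon$ for all $n$, and less than $\delta$ for $n=N$.}
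\end{gathered}
\end{equation}

Let $A_\eta$ be the set of points whose orbits reach $B$ and never meet $D(v,\eta)$. We claim that $Z_0\subset\ol A_\eta$ for small $\eta$. The Fatou points of $Z_0$ belong to $A_\eta$. For the others, apply \eqref{shrink} with $\varepsilon=\dist(v,\partial W)/2$. Choose finitely many iterated preimages of $0$ which come within $\delta$ of every point of $J(R_0)$. Their orbits are finite and miss $v$, so they miss $D(v,\eta)$ for some $\eta<\varepsilon$. Given $z\in Z_0\cap J(R_0)$, pull back one of these points near $R_0^n(z)$ along the orbit of $z$. The result belongs to $A_\eta$ and tends to $z$ as $n\to\infty$.

Fix a small $\eta$, and now apply \eqref{shrink} with $\varepsilon=\eta/2$. Restrict $\la$ to a disk on which $\dist(v_\la,v)<\eta/2$ and $\dist(R_\la^j,R_0^j)<\delta$ for $j\le N$. We may also assume that the motion of $B$ pulls back to $A_\eta\cap R_0^{-N}(B)$, and moves points there by less than $\delta$.

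We extend the motion to $A_\eta$, with the same bound, by induction on the time of entry to $B$. Suppose that it is defined at $R_0(z)$ and that $R_0^N(z)\notin B$. The point $h_\la(R_0z)$ differs from $v_\la$ by the bound, and from $R_\la(0)$ by injectivity. So it has a holomorphic preimage $h_\la(z)$ with $h_0(z)=z$, and injectivity is preserved. Since $R_0^N(h_\la z)\in D(R_0^Nz,2\delta)$ for all $\la$, \eqref{shrink} gives $\dist(h_\la z,z)<\delta$.

By the $\la$-Lemma the motion extends to $Z_0$. It avoids $v_\la$, so it pulls back to $Z_1$. S\l odkowski's theorem \cite{Sl} extends it to the sphere. This proves (a).

If $v_\la\equiv h_\la(v)$, then all the maps $R_\la$ are postcritically finite. This contradicts Thurston's rigidity theorem \cite{DH3}, because flexible Latt\`es maps have square degree. We obtain (b) by shrinking the parameter disk.

Finally, apply \eqref{shrink} in blocks of $N$ steps. The pullbacks in (c) have diameter less than $\eta/2$, so they miss $v_\la$. For small $\eta$ they also miss $0$ if $0$ is periodic. If $0$ is not periodic, none of them contains two distinct points of its orbit, so at most one pullback in a chain contains $0$.
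\end{proof}

\section{A puzzle partition for $R_\la$}\label{sec:puzzle}

Fix $\la\in\ol\Delta_0$ and write $R=R_\la$. Put
\[
W^\la=h_\la(W),\qquad Z_n^\la=R^{-n}(h_\la Z_0),\qquad Z_\infty^\la=\bigcup_n Z_n^\la .
\]
The \emph{puzzle pieces of depth $n$} are the components of $\Chat\sm Z_n^\la$. By Lemmas \ref{nice} and \ref{motion}, the pieces of depth $0$ are $W^\la$ and the domains of first entry to $W^\la$. The latter are also pieces of depth $1$. The remaining pieces of depth $1$ are the domains of first return to $W^\la$. The map $R$ sends each piece of depth $n+1$ onto a piece of depth $n$, and does so conformally unless the piece contains $\infty$.

\begin{Lem}\label{pieces}
\begin{itemize}
\item[(a)] The pieces are Jordan domains whose closures miss the orbit of $0$. Those of any fixed depth have diameters tending to zero.
\item[(b)] The first return map on a return domain extends to a double branched covering of $h_\la(W^+)$ by a subdomain of $W^\la$.
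\item[(c)] The set $Z_n^\la\sm\{0,\infty\}$ is connected.
\end{itemize}
\end{Lem}

\begin{proof}
(a) The closure of each piece is mapped into $\ol{W^\la}$ by an iterate, so it misses the orbit of $0$. It thus contains at most one critical value, and the components of the preimage of such a Jordan domain are Jordan domains. The diameters tend to zero for $\la=0$ and $n=0$ by subhyperbolicity. This property is preserved by $h_\la$ and by taking preimages.

(b) Let $Y$ have return time $r$, and let $Y^+\supset Y$ be the component of $R^{-r}(h_\la W^+)$. For $0\le j<r$, the domain $R^j(Y^+)$ misses $\partial W^\la$. Hence $Y^+\subset W^\la$, and $R^j(Y^+)$ misses $W^\la\ni v_\la$ for $0<j<r$. So only the last step is branched.

(c) Suppose the set splits into two non-empty relatively closed parts. For each piece $Y$ of depth $n$, the connected set $\partial Y\sm\{\infty\}$ lies in one part. Add $Y\sm\{\infty\}$ to that part. By (a), this splits $\C\sm\{0\}$ into two closed sets, which is absurd.
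\end{proof}

Let $Y$ be a piece of depth $n$. If $R^n(Y)\ne W^\la$, then $Y$ is also a piece of depth $n+1$. If $R^n(Y)=W^\la$, then the pieces of depth $n+1$ in $Y$ are compactly contained in $Y$, and we say that $Y$ \emph{splits} at depth $n$. Every piece splits at exactly one depth $n$, and we let $d(Y)$ be the degree of $R^n:Y\to W^\la$. A piece of depth $m$ has $d(Y)\le2^{m+1}$. By Lemma \ref{pieces}(b) there is $\mu>0$ such that
\begin{equation}\label{modulus}
\md(Y\sm\ol{Y'})\ge\mu/d(Y)\qquad\text{for all pieces }Y'\subsetneq Y .
\end{equation}

A \emph{nest} is a sequence $Y_0\supset Y_1\supset\cdots$, where $Y_n$ is a piece of depth $n$. The map $R$ acts on nests. If $v_\la\notin Z_\infty^\la$, the pieces $V_n\ni\infty$ form the \emph{critical nest}.

\begin{Prop}\label{diverge}
Suppose that a nest is not eventually mapped to a periodic critical nest. Then $\sum1/d(Y)=\infty$, the sum being over its distinct members. In particular, the nest shrinks to a point.
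\end{Prop}

\begin{proof}
The last claim follows from \eqref{modulus} and the Gr\"otzsch inequality.

Suppose that for some $N$ only finitely many iterates of the nest have $\infty$ in their member of depth $N$. Then $d$ is bounded on the nest, and we are done. So we may assume that the critical nest exists and that the iterates of our nest visit every $V_N$ infinitely often.

Assume first that the critical nest is not periodic. We claim that its own sum diverges. If it is not recurrent, this was just shown. If it is recurrent, call $V_{n+k}$ a child of $V_n$ when $R^k$ maps $V_{n+k}$ onto $V_n$ with degree $2$ and maps $V_{n+k+1}$ onto $V_{n+1}$. The tableau lemma of Branner--Hubbard and Yoccoz \cite{BH,Mi} says that, for a recurrent non-periodic critical nest, the sum of $2^{-\text{generation}}$ over the descendants of any $V_n$ is infinite. This lemma is combinatorial: it needs only the Markov property and a single simple critical point in the pieces. If $V_n$ splits at depth $n$, its child splits at depth $n+k$ and has $d(V_{n+k})=2d(V_n)$. The claim follows.

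Now let $V_n$ split at depth $n$, and let $j$ be the time of the first visit of our nest $(Y_m)$ to $V_{n+1}$. Then $R^j:Y_{n+j}\to V_n$ is conformal, so $d(Y_{n+j})=d(V_n)$. Different $n$ give different pieces, and the sum for $(Y_m)$ diverges.

Assume finally that the critical nest has period $r$. Take $N$ so large that the $r$ nests of its cycle have distinct members of depth $N$. If a nest agrees with the critical one exactly to depth $n\ge N+r$, then its image under $R^r$ agrees with it exactly to depth $n-r$. So there are arbitrarily large $j$ for which $Y'=R^j(Y_{N+r+j})$ lies in $V_N\sm V_{N+r}$. Such a piece contains no postcritical point. Hence $d(Y_{N+r+j})=d(Y')\le2^{N+r+1}$.
\end{proof}

\section{Combinatorics of the puzzle}

From now on $c\in\MM$ is close to $c_0$, and $K_c$ is locally connected. Let $w\in S$ be the critical value of $f_c$.

\subsection{The puzzle of the formal mating}

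\begin{Lem}\label{transfer}
There is an orientation preserving homeomorphism $H:S_c\to S_{c_0}$, equal to the identity on the plane of $P$, with the following properties. The sets $\Gamma_i=(\phi_0\circ H)^{-1}(Z_i)$, $i=0,1$, are unions of ray classes, and $\Gamma_1=F_c^{-1}(\Gamma_0)$. On $\Gamma_1$ the map $H$ conjugates $F_c$ to $F_{c_0}$, preserves the angles of long rays, and maps ray classes onto ray classes. Moreover, $\phi_0(H(w))\to v$ as $c\to c_0$.
\end{Lem}

\begin{proof}
Let $\Theta$ be the set of angles $t$ with $\phi_0(\rho(t))\in Z_0$. It is closed and forward invariant, and $\theta_0\notin\Theta$. Pull back the rays $t_\pm/2^n$ of $f_{c_0}$ along the orbit of $c_0$. This gives rays with angles $s_-<\theta_0<s_+$ which land together at an iterated preimage of $\alpha$ and bound a sector $\Sigma\ni c_0$. Only one ray lands at $c_0$, so for large $n$
\begin{equation}\label{sector}
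\text{no ray with an angle in $\Theta$ lands in $\ol\Sigma$.}
\end{equation}
The orbit of the vertex of $\Sigma$ misses the critical point. Hence the rays at the vertex persist for all $c$ in a disk about $c_0$. The sector continues to contain $c$, and \eqref{sector} remains true.

Let $\Theta'$ be the set of $t$ such that $2^jt\notin(s_-,s_+)$ for all $j\ge1$. For $c$ in this disk, the rays with angles in $\Theta'$ meet no precritical point. Together with a neighborhood of infinity, they move holomorphically by the B\"ottcher coordinate. Extend the motion to the plane by S\l odkowski's theorem. Its inverse, extended by the identity, is $H$.

The part of $\Gamma_1$ in the plane of $f_c$ is the union of the closed rays with $2t\in\Theta$, and these angles lie in $\Theta'$. It remains to check that no new ray $t'$ lands together with such a ray $t$. If $t'$ lands with $t$ for $f_c$, then \eqref{sector} gives $t'\in\Theta'$. Applying $H$, we see that the two rays also land together for $f_{c_0}$.
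\end{proof}

Put $\Gamma_n=F^{-n}(\Gamma_0)$ and $\Gamma_\infty=\bigcup\Gamma_n$. These sets are unions of ray classes, and $\Gamma_0$ contains $H^{-1}(E)$. The components of $S\sm\Gamma_n$ are the \emph{formal pieces} of depth $n$. Each point outside $\Gamma_\infty$ determines a nest of formal pieces.

We compare these with Yoccoz' puzzle for $f_c$, which is cut out by the rays landing at $\alpha$ and its iterated preimages. If $z\in K_c$ is not such a preimage, its \emph{impression} is the intersection of the closed Yoccoz pieces containing it. Yoccoz' theorem \cite{Hu,Mi} gives two possibilities.
\begin{itemize}
\item[(Y1)] All impressions are points. This is the case when $f_c$ is non-renormalizable.
\item[(Y2)] The impression $K'$ of the critical point has some period $r\ge2$ and is the filled Julia set of a quadratic-like restriction of $f_c^r$. Every non-trivial impression is a \emph{copy} of $K'$, that is, some iterate maps it homeomorphically onto $K'$.
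\end{itemize}

\begin{Lem}\label{formal}
\begin{itemize}
\item[(a)] Each ray class outside $\Gamma_\infty$ contains exactly one point of $K_c$.
\item[(b)] Points of $K_c\sm\Gamma_\infty$ with the same formal nest have the same impression.
\item[(c)] In case {\rm(Y2)}, each copy of $K'$ is disjoint from $\Gamma_\infty$, and so lies in a single formal nest.
\end{itemize}
\end{Lem}

\begin{proof}
(a) By \eqref{absorb}, such a class contains no interior or biaccessible point of $K_P$. It is therefore an interior point of $K_c$, or a union of long rays with a common $c$-end.

(b) Points in different Yoccoz pieces of depth $n$ are separated by two rays landing at a point of $f_c^{-n}(\alpha)$. Continue these to long rays, and join their $P$-ends in the tree $P^{-n}(T)$. We obtain a Jordan curve in $\Gamma_n$ which separates the two points.

(c) The impression $f_c(K')$ lies in $\ol\Sigma$, so it misses $\Gamma_0$ by \eqref{sector}. Every point of a copy visits $f_c(K')$ at arbitrarily late times, whereas $\Gamma_0$ is forward invariant.
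\end{proof}

\subsection{Markings}

\begin{Def}
For $n\ge1$, an \emph{$n$-marking} of $R_\la$ is a monotone map $\Phi:S\to\Chat$ of degree $+1$ such that
\begin{itemize}
\item $\Phi=h_\la\circ\phi_0\circ H$ on $\Gamma_1$;
\item $\Phi^{-1}(Z_n^\la)=\Gamma_n$, and the fibers over $Z_n^\la$ are ray classes;
\item $R_\la\circ\Phi=\Phi\circ F$ on $\Gamma_n$.
\end{itemize}
\end{Def}

By Lemmas \ref{motion} and \ref{transfer}, $\Phi_1^\la=h_\la\circ\phi_0\circ H$ is a $1$-marking.

Being monotone, an $n$-marking induces a bijection $\tl Y\mapsto\Phi(\tl Y)$ from formal pieces to pieces at each depth $j\le n$, and $\partial\Phi(\tl Y)=\Phi(\partial\tl Y)$. By Lemma \ref{pieces}(a), a piece is determined by its boundary. Hence the bijection depends only on $\Phi|_{\Gamma_j}$, and it respects the dynamics.

\begin{Lem}\label{lift}
Let $\Phi$ be an $n$-marking of $R_\la$ with $\Phi(w)=v_\la$. There is a unique $(n+1)$-marking $\Phi'$ such that $R_\la\circ\Phi'=\Phi\circ F$, and it equals $\Phi$ on $\Gamma_n$. Its fibers are the components of the $F$-preimages of the fibers of $\Phi$.
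\end{Lem}

\begin{proof}
Write $R_\la(z)=M(z^2)$. The map $\Psi=M^{-1}\circ\Phi$ sends the critical values of $F$ to $0$ and $\infty$. The fibers of a monotone map of spheres are non-separating continua. So $A=\Psi^{-1}(\C\sm\{0\})$ is an annulus. As $\Psi$ has degree one, it induces an isomorphism $\pi_1(A)\to\pi_1(\C\sm\{0\})$.

Over $A$, the map $F$ is a connected double covering. Therefore $\Psi\circ F$ has exactly two continuous square roots $\pm\Phi':S\to\Chat$, and they change sign under the deck involution of $F$. They have degree one. A fiber of $\Phi'$ over $0$ or $\infty$ is the full preimage of a continuum containing a critical value, and so is connected. Every other fiber is mapped by $F$ homeomorphically onto a fiber of $\Phi$. Since chains of long rays lift under $F$, the fibers over $Z_{n+1}^\la$ are ray classes.

On $\Gamma_n$ we have $R_\la\circ\Phi'=R_\la\circ\Phi$, so $\Phi'=\pm\Phi$ pointwise. The sign is locally constant on $\Phi^{-1}(Z_n^\la\sm\{0,\infty\})$, and this set is connected by Lemma \ref{pieces}(c). Thus one of the two roots equals $\Phi$ on $\Gamma_n$. That root is the required marking.
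\end{proof}

Suppose that $w$ lies in a formal piece $\tl W_n$ of depth $n$, and that we know only $v_\la\in\Phi(\tl W_n)$. We can then \emph{correct} $\Phi$: we compose it with a homeomorphism which is supported in $\Phi(\tl W_n)$ and moves $\Phi(w)$ to $v_\la$. The result is an $n$-marking to which Lemma \ref{lift} applies.

\subsection{Parameter puzzle pieces}
We start with the family $\Phi_1^\la$, $\la\in\Delta_0$. Suppose that $n$-markings $\Phi_n^\la$ are defined for $\la$ in an open set $\Delta_{n-1}$, depend continuously on $\la$, and have fibers independent of $\la$. They then differ from each other by a continuous family of homeomorphisms of $\Chat$. If $w\notin\Gamma_n$, these homeomorphisms identify all the pieces $\Phi_n^\la(\tl W_n)$ with the unit disk, and the set
\[
\Delta_n=\{\la\in\Delta_{n-1}:\ v_\la\in\Phi_n^\la(\tl W_n)\}
\]
is open. Using this identification we choose corrections continuously over $\Delta_n$. Lifting the corrected maps gives a family $\Phi_{n+1}^\la$, $\la\in\Delta_n$, with the same properties.

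\begin{Prop}\label{para}
Let $c$ be sufficiently close to $c_0$. If $w\notin\Gamma_\infty$, then $\bigcap\Delta_n$ is compact and non-empty. If $w\in\Gamma_m\sm\Gamma_{m-1}$, then $\Phi_m^\la(w)=v_\la$ for some $\la\in\Delta_{m-1}$.
\end{Prop}

\begin{proof}
Put $C_n=\tl W_n$ if $w\notin\Gamma_n$, and $C_n=\{w\}$ otherwise. Call $m$ a \emph{step} if $C_m\ne C_{m-1}$. We prove the following by induction over the steps:
\begin{itemize}
\item[(i)] the set $\KK_m=\{\la\in\Delta_{m-1}: v_\la\in\Phi_m^\la(\ol C_m)\}$ is compact;
\item[(ii)] the function $\la\mapsto v_\la-\Phi_m^\la(w)$ on $\Delta_{m-1}$ has non-zero Brouwer degree over $0$.
\end{itemize}
The degree is defined because of (i).

The first step is $m=1$. By Lemma \ref{motion}(b), the holomorphic function $v_\la-h_\la(v)$ has positive degree on $\Delta_0$. Choose a disk $D\ni v$ such that $v_\la\notin h_\la(\ol D)$ for $\la\in\partial\Delta_0$. The point $v$ never returns to $\ol W$, so it is not in the closure of any piece of depth $1$ of $R_0$. By Lemma \ref{pieces}(a), the pieces of depth $1$ which come close to $v$ are small. Hence $\phi_0(H(\ol C_1))\subset D$ for $c$ close to $c_0$. This gives (i) and (ii).

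Let $m$ be a step with $w\notin\Gamma_m$, and let $n+1$ be the next step. Then $\tl W_n=\tl W_m$ and $\Delta_n=\Delta_m$. For $\la\in\KK_m$, the iterate $R_\la^n$ maps $Y^\la=\Phi_m^\la(\tl W_m)$ properly onto $W^\la$. The set $C=F^n(\ol C_{n+1})$ is a point of $\Gamma_1$ or the closure of a formal piece of depth $1$, and $\Phi_1^\la(C)\subset W^\la$. Consider the compact set
\[
X=\{(\la,z):\ \la\in\KK_m,\ z\in\ol{Y^\la},\ R_\la^n(z)\in\Phi_1^\la(C)\}.
\]
Every $(\la,z)\in X$ has $z\in Y^\la$. So, when we identify the domains $Y^\la$ with the unit disk, $X$ projects into a smaller closed round disk $D'$. We may assume that $D'$ also contains the constant section $\Phi_m^\la(w)$. Since markings respect the dynamics of pieces, $X$ contains $\{\la\}\times\Phi_{n+1}^\la(\ol C_{n+1})$ for all $\la\in\Delta_m$.

The parameters $\la\in\KK_m$ for which $v_\la$ corresponds to a point of $D'$ form a compact subset of $\Delta_m$. This subset contains $\KK_{n+1}$, which proves (i). It also contains all zeros which occur while $\Phi_m^\la(w)$ is deformed to $\Phi_{n+1}^\la(w)$ along a straight segment in $D'$. So the degree is unchanged, which proves (ii).

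If $w\in\Gamma_m\sm\Gamma_{m-1}$, then $m$ is the last step, and (ii) provides $\la$. Otherwise there are infinitely many steps, and $\emptyset\ne\KK_{n+1}\subset\Delta_m\subset\KK_m$ for consecutive steps $m$ and $n+1$.
\end{proof}

For any parameter given by Proposition \ref{para}, we obtain $n$-markings $\Phi_n$ of $R_\la$ for all $n$, with $\Phi_{n+1}=\Phi_n$ on $\Gamma_n$. When $w\in\Gamma_m$, no corrections are needed from depth $m$ on. Formal nests now correspond bijectively to nests of $R_\la$. If $w\notin\Gamma_\infty$, the formal nest $(\tl V_n)$ of the critical point of $f_c$ corresponds to $(V_n)$. By Lemma \ref{formal}, there is a periodic critical nest exactly in case (Y2), and its period is then $r$.

\section{Existence of a mating}

\subsection{The choice of the parameter}
In case (Y1) we take any $\la$ given by Proposition \ref{para}. In case (Y2) we need one more condition.

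\begin{Lem}\label{hybrid}
In case {\rm(Y2)} there is $\la\in\bigcap\Delta_n$ such that, for large $N$, the map $R_\la^r:V_{N+r}\to V_N$ is quadratic-like and hybrid equivalent to $f_c^r$ near $K'$.
\end{Lem}

\begin{proof}
Take $N$ so large that the sets $f_c^j(K')$, $0\le j<r$, lie in different formal pieces of depth $N$. For $\la\in\Delta_{N+r}$ the pieces $V_j$, $j\le N+r$, are given by the marking and move continuously. The maps $G_\la=R_\la^r:V_{N+r}\to V_N$ form an analytic family of quadratic-like maps.

Its connectedness locus is $\bigcap\Delta_n$. Indeed, for $\la$ in this intersection the critical point does not escape. Conversely, suppose that it does not escape, and that $\la\in\Delta_n$ with $n\ge N+r$. We have $V_{j+r}=G_\la^{-1}(V_j)$ for $N\le j\le n-r$, so the filled Julia set lies in $V_n$. Thus $R_\la^{r-1}(v_\la)\in V_{n+2-r}$. Now $R_\la^{r-1}$ is injective on $\Phi_{n+1}^\la(\tl W_n)$ and maps $\Phi_{n+1}^\la(\tl W_{n+1})$ onto $V_{n+2-r}$. So $\la\in\Delta_{n+1}$.

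Douady and Hubbard \cite[Chapters II and IV]{DH2} proved the following for analytic families of quadratic-like maps over a plane domain. Straightening is a continuous map from the connectedness locus to $\MM$, and it is open unless the locus is the whole domain. Apply this on a component of $\Delta_{N+r}$ which meets the compact set $\bigcap\Delta_n$. The image is open and closed in $\MM$, so every hybrid class with connected Julia set occurs.
\end{proof}

Fix $\la$ as above and write $R=R_\la$. In case (Y2) put $K''=\bigcap V_n$, and let $\eta$ be a hybrid conjugacy from a neighborhood of $K'$ to a neighborhood of $K''$.

\subsection{Construction of the semiconjugacy}
We define $\phi:S\to\Chat$ as follows. On $\Gamma_n$ put $\phi=\Phi_n$. Any other ray class contains a unique point $x\in K_c$, by Lemma \ref{formal}(a), and we give $\phi$ a constant value on the class.
\begin{itemize}
\item If $x$ is not in a copy of $K'$, then the corresponding nest of $R$ shrinks to a point, by Lemma \ref{formal}(b) and Proposition \ref{diverge}. This point is $\phi(x)$.
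\item If $x$ first enters $K'$ at time $j$, then $R^j$ maps the deep members of the corresponding nest conformally onto critical pieces. With this branch of the inverse, put $\phi(x)=R^{-j}(\eta(F^jx))$.
\end{itemize}
By construction $\phi\circ F=R\circ\phi$, and $\phi$ maps each formal piece into the corresponding piece of $R$.

\begin{Lem}\label{small}
In case {\rm(Y2)}, the restriction $\phi|_{K_c}$ is continuous at every point of every copy of $K'$.
\end{Lem}

\begin{proof}
It is enough to treat $K'$. We show that $\dist(\phi(x),\eta(x))\to0$ as $x\in K_c\sm K'$ approaches $K'$.

An arc in $K_c$ with both ends in $K'$ stays in $K'$, since it could leave and re-enter a closed Yoccoz piece only through the same vertex. So $K'$ is locally connected, and hence so is $K''$. For large $N$, the external angle of the straightened polynomial defines a continuous function
\[
\omega:V_{N-r}\sm K''\to\T,\qquad \omega\circ R^r=2\omega\ \text{ on }V_N\sm K''.
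\]
By Carath\'eodory's Theorem, it suffices to prove that $\omega(\phi(x))-\omega(\eta(x))\to0$.

Choose a continuous $\tl\omega:\tl V_{N-r}\sm K'\to\T$ which equals $\omega\circ\eta$ near $K'$. The function $2\tl\omega-\tl\omega\circ F^r$ on the annulus $\tl V_N\sm K'$ vanishes near $K'$. It therefore lifts to a real function $e$ which vanishes near $K'$ and is bounded on $\tl V_{N+r}\sm K'$.

For $k\ge0$ put $m_k=N+(k+1)r$ and
\[
A_k=\Phi_{m_k}^{-1}\big(\ol V_{m_k-r}\sm V_{m_k}\big).
\]
Set $\Psi=\Phi_{m_k}$ on $A_k$. Since $A_k\cap A_{k+1}\subset\Gamma_{m_k}$, this defines a continuous map on the annulus $\Omega=\tl V_N\sm\bigcap\tl V_n$. By Lemma \ref{formal}(b), $\Omega$ contains all points of $K_c\sm K'$ close to $K'$. The corrections are supported in the critical value pieces, so $R\circ\Phi_{n+1}=\Phi_n\circ F$ outside $\tl V_{n+1}$. It follows that $R^r\circ\Psi=\Psi\circ F^r$ on $A_k$ for $k\ge1$.

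Both $\omega\circ\Psi$ and $\tl\omega$ have degree one on a core curve of $\Omega$. Their difference thus lifts to a real function $u$. After adding an integer to $u$, we have $u\circ F^r=2u+e$ on $\Omega\cap\tl V_{N+r}$. For $x\in A_k$, $k\ge2$, this gives
\[
|u(x)|\le\sum_{i=0}^{k-2}2^{-i-1}|e(F^{ri}x)|+2^{1-k}\max_{A_1}|u| .
\]
As $x$ approaches $K'$, the index $k$ tends to infinity, and so does the number of initial terms which vanish. Hence $\omega(\Psi(x))-\omega(\eta(x))\to0$.

Finally, $\phi(x)$ and $\Psi(x)$ are either equal or lie in the same piece of depth $m_k$. The iterate $R^{r(k-1)}$ maps this piece onto a piece of depth $m_1$ in $V_{m_0}\sm V_{m_1}$. On the latter pieces, the real lifts of $\omega$ have uniformly bounded oscillation, by Lemma \ref{pieces}(a). So $\omega(\phi(x))-\omega(\Psi(x))=O(2^{-k})$.
\end{proof}

\begin{Lem}\label{cont}
The map $\phi$ is continuous, and holomorphic in the interiors of $K_P$ and $K_c$.
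\end{Lem}

\begin{proof}
The interior of $K_c$ lies in the copies of $K'$, and $\eta$ is conformal in the interior of $K'$. Each bounded Fatou component of $P$ has its closure in some $\Gamma_n$, where $\phi$ is continuous. Near the critical cycle of $P$, the map $\phi=h_\la\circ\phi_0$ is holomorphic. By the functional equation it is holomorphic in all of the interior of $K_P$.

Now let $y_i\to x$. To prove $\phi(y_i)\to\phi(x)$, we may pass to subsequences.

Suppose that $x\in\Gamma_n$. The points $\phi(y_i)$ and $\Phi_n(y_i)$ are equal or lie in the same piece of depth $n$. By Lemma \ref{pieces}(a) we are done, unless all $y_i$ lie in one formal piece $\tl Y$. In that case, increase $n$ to just beyond the depth at which this piece splits. Each new formal piece in $\tl Y$ has its closure in $\tl Y\not\ni x$, so it contains only finitely many $y_i$. The previous argument then applies.

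If $x\notin\Gamma_\infty$ and the corresponding nest shrinks to a point, continuity at $x$ is immediate.

There remains the case in which $x$ is ray equivalent to a point of a copy of $K'$. If $y_i\in K_c$, apply Lemma \ref{small}. If $y_i\in\rho(t_i)$, we may assume that $t_i\to t$. Then $x\in\rho(t)$, and we apply Lemma \ref{small} to the $c$-ends. Otherwise $y_i$ lies in a bounded Fatou component $U_i$ of $P$. Since $x\notin\Gamma_\infty$, these components shrink to $x$. The previous case gives $\phi(\partial U_i)\to\phi(x)$. The sets $\phi(\ol U_i)$ lie in a fixed piece, so the Maximum Principle gives $\phi(U_i)\to\phi(x)$.
\end{proof}

\begin{Lem}
The map $\phi$ has degree $+1$, and its fibers are the ray classes.
\end{Lem}

\begin{proof}
The Jordan domain $W^\la$ has the same preimage under $\phi$ and $\Phi_1$, and the two maps agree on the boundary of this preimage. So they have the same degree.

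We have $\phi^{-1}(Z_n^\la)=\Gamma_n$, and the fibers over $Z_n^\la$ are ray classes by the definition of a marking. Suppose that two classes outside $\Gamma_\infty$ have the same image. Then they have the same formal nest, so their points in $K_c$ lie in one impression, by Lemma \ref{formal}(b). This impression is a point or a copy of $K'$, and $\phi$ is injective on it. So the classes coincide.
\end{proof}

This proves:

\medskip\noindent
{\bf Main Theorem, the existence part.} {\it If $P$ is postcritically finite, $c\in\MM$ is sufficiently close to an admissible parameter, and $K_c$ is locally connected, then $P$ and $f_c$ are conformally mateable.}

\section{Uniqueness of mating}

\subsection{Rigidity}
Let $f_c$ be non-renormalizable. Let $(R,\phi)$ be the mating just constructed, and let $(R',\phi')$ be any conformal mating of the same pair. Then $\psi=\phi'\circ\phi^{-1}$ is an orientation preserving homeomorphism conjugating $R$ to $R'$.

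The iterated preimages of the repelling fixed point $1$ are dense in $\phi(\partial K_P)$. Hence the Fatou set of $R$ is the image of the interior of $K_P$, and $\psi$ is conformal there. In particular, $R$ has no parabolic cycles. We will show that $\psi$ is a M\"obius map.

Call $z\in J(R)$ \emph{$(d,\delta)$-conical} if, for infinitely many $n$, the pullback of $D(R^nz,\delta)$ to $z$ has degree at most $d$. We use two known facts about such points.

First, apply the Koebe distortion theorem for maps of bounded degree to both $R$ and $R'$, as in \cite{PR,Ha}. It gives arbitrarily small neighborhoods $A$ of $z$ such that $A$ and $\psi(A)$ both have eccentricity bounded in terms of $d$, $\delta$ and $\psi$. Here the eccentricity of a set is the least ratio of the radii of two concentric disks between which it lies. In the language of \cite{N1}, this bounds the \emph{eccentric distortion} of $\psi$ at $z$.

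Second, a rational map with an invariant line field on a positive area set of conical points is a flexible Latt\`es map \cite{Ha,MM}. Its degree is then not $2$.

Recall that a compact set has \emph{absolute area zero} if its complement cannot be embedded conformally in $\Chat$ so as to omit a set of positive area.

\begin{Lem}\label{conical}
There is a countable union $X$ of compact sets of absolute area zero such that every point of $J(R)\sm X$ is conical. Almost every such point is conical with the same constants.
\end{Lem}

\begin{proof}
If $v_\la\in Z_\infty^\la$, no critical point in $J(R)$ is recurrent. All points of $J(R)$ are then conical with the same constants, by Ma\~n\'e's theorem \cite{Ma,CJY}. So assume that the critical nest exists.

We begin with an observation. Suppose that the nest of $z$ has infinitely many distinct members with $d(Y)\le d$. Follow each map $Y\to W^\la$ by one more return, extended as in Lemma \ref{pieces}(b). This shows that $z$ is $(2d,\delta)$-conical, where $\delta=\dist(W^\la,\partial h_\la(W^+))$.

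Let $E_N$ be the set of Julia points whose orbits miss $V_N$. Its points are conical: use Lemma \ref{motion}(c) for those in $Z_\infty^\la$, and the observation for the others. The set $E_N$ is closed, forward invariant and nowhere dense. So every disk of a given radius contains a disk of definite size outside $E_N$. Pulling these disks back with bounded degree, we see that $E_N$ has no Lebesgue density points. Thus $E_N$ has zero area, as does $J(R)\cap Z_\infty^\la$. It remains to consider points $z\notin Z_\infty^\la$ whose orbits enter every $V_N$.

Suppose first that the times between successive returns of $v_\la$ to $W^\la$ are unbounded. Given $s$, let $j$ be the first time at which $R^j(v_\la)$ lies in a piece $U$ of depth $0$ with entry time at least $s$. The pullback of $U$ to $v_\la$ is conformal, since otherwise $v_\la$ would have visited $U$ earlier. So $d(V_{j+1})\le4$, and $j\to\infty$ with $s$. The pullback of $V_{j+1}$ to $z$ at the time of first entry is conformal too. The observation applies with $d=4$, and we take $X=\emptyset$.

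Suppose now that these times are bounded. Then the orbit of $v_\la$ meets only finitely many return domains $U_1,\dots,U_k$. Let $K$ be the compact set of points of $\bigcup U_i$ which stay in $\bigcup U_i$ under all iterates of the return map, and put $X=\bigcup_n R^{-n}(K)$. If $z\notin X$, its orbit infinitely often enters a return domain free of postcritical points. The observation then applies with $d=2$.

Choose an annulus $A\subset W^\la$ which is adjacent to $\partial W^\la$ and surrounds all the $\ol U_i$. For each piece $Y$ meeting $K$, the critical values of $Y\to W^\la$ lie in $\bigcup U_i$. So the preimage of $A$ in $Y$ is an annulus of modulus $(\md A)/d(Y)$, which surrounds all smaller pieces in $Y$ that meet $K$. These annuli are disjoint. By Proposition \ref{diverge}, their moduli have infinite sum along every nested sequence. By the criterion of \cite[Theorem 2.16]{Mc}, this implies that $K$ has absolute area zero. The same argument applies to each $R^{-n}(K)$.
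\end{proof}

Compact sets of absolute area zero are negligible for extremal distances \cite{AB}, and countable unions of them belong to Ntalampekos' class CNED \cite{N2}. His criterion \cite{N1} states that a homeomorphism between plane domains is quasiconformal if its eccentric distortion is finite outside a CNED set, and uniformly bounded outside a further set of zero area.

Applying this in coordinate disks, we conclude from Lemma \ref{conical} that $\psi$ is quasiconformal. Its Beltrami coefficient is $R$-invariant and vanishes on the Fatou set. Almost every Julia point is conical, so the coefficient vanishes almost everywhere. Hence $\psi$ is a M\"obius map.

\medskip\noindent
{\bf Main Theorem, the uniqueness part.} {\it If, in the existence part, $f_c$ is non-renormalizable, then any two conformal matings of $P$ and $f_c$ are M\"obius conjugate.}

\subsection{Conclusion of the proof}\label{sec:end}
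For postcritically finite $P$, let $\UU$ be a union of sufficiently small disks about the admissible parameters. Lemma \ref{dense} gives the density statement.

Let $P_1$ be hyperbolic, and let $P$ be the center of its hyperbolic component. The same set $\UU$ serves for $P_1$, by the usual surgery, which we recall. There is a homeomorphism $\kappa:K_P\to K_{P_1}$ which respects external angles, is uniformly quasiconformal in the interior, and is a conjugacy outside a compact subset of the interior. Given a mating $(R,\phi)$ of $P$ and $f_c$, transport $P_1$ and the complex structure of the interior of $K_{P_1}$ by $\phi\circ\kappa^{-1}$. Keep $R$ and the standard structure elsewhere. We obtain a quasiregular map with an invariant structure of bounded dilatation. Straightening it gives a mating of $P_1$ and $f_c$.

This surgery is reversible. Two matings of $P_1$ with a non-renormalizable $f_c$ yield two matings of $P$, whose natural conjugacy is a M\"obius map. The natural conjugacy between the original two is therefore quasiconformal with zero dilatation. This completes the proof of the Main Theorem.

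\begin{proof}[Proof of the Corollary]
Only countably many sets $\UU$ occur. For each of them, $\UU\cup L$ contains an open dense subset of $\partial\MM$. The main cardioid and the countably many small copies of $\MM$ are closed, and they contain no parameter whose critical orbit lands on $\beta$. Such parameters are dense in $\partial\MM$, so each of these closed sets is nowhere dense in $\partial\MM$. Outside them, $f_c$ satisfies (Y1) and $K_c$ is locally connected by Yoccoz' theorem. The proof of uniqueness used only (Y1), so Baire's theorem finishes the proof.
\end{proof}

\begin{thebibliography}{CJY}
\bibitem[AB]{AB} L. Ahlfors, A. Beurling, \emph{Conformal invariants and function-theoretic null-sets}, Acta Math. 83 (1950).
\bibitem[AY]{AY} M. Aspenberg, M. Yampolsky, \emph{Mating non-renormalizable quadratic polynomials}, Comm. Math. Phys. 287 (2009); arXiv:math/0610343.
\bibitem[BH]{BH} B. Branner, J. H. Hubbard, \emph{The iteration of cubic polynomials II}, Acta Math. 169 (1992).
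\bibitem[CJY]{CJY} L. Carleson, P. Jones, J.-C. Yoccoz, \emph{Julia and John}, Bol. Soc. Brasil. Mat. 25 (1994).
\bibitem[DH1]{DH1} A. Douady, J. H. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes}, Publ. Math. d'Orsay, 1984--85.
\bibitem[DH2]{DH2} A. Douady, J. H. Hubbard, \emph{On the dynamics of polynomial-like mappings}, Ann. Sci. \'Ec. Norm. Sup. 18 (1985).
\bibitem[DH3]{DH3} A. Douady, J. H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993).
\bibitem[Du]{Du} D. Dudko, \emph{Matings with laminations}, arXiv:1112.4780.
\bibitem[FZ]{FZ} Y. Fu, Y. Zhang, \emph{Mating Siegel and Thurston quadratic polynomials}, arXiv:2402.17475.
\bibitem[GP]{GP} N. Gao, W. Peng, \emph{Local connectivity and rigidity of complex polynomials}, arXiv:2612.49748.
\bibitem[Ha]{Ha} P. Ha\"{\i}ssinsky, \emph{Rigidity and expansion for rational maps}, J. London Math. Soc. 63 (2001).
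\bibitem[HT]{HT} P. Ha\"{\i}ssinsky, Tan Lei, \emph{Convergence of pinching deformations and matings of geometrically finite polynomials}, Fund. Math. 181 (2004).
\bibitem[Hu]{Hu} J. H. Hubbard, \emph{Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz}, in Topological Methods in Modern Mathematics, 1993.
\bibitem[Ju]{Ju} W. Jung, \emph{Quadratic matings and ray connections}, arXiv:1707.00630.
\bibitem[Ly]{Ly} M. Lyubich, \emph{Dynamics of quadratic polynomials III: parapuzzle and SBR measures}, Ast\'erisque 261 (2000).
\bibitem[Ma]{Ma} R. Ma\~n\'e, \emph{On a theorem of Fatou}, Bol. Soc. Brasil. Mat. 24 (1993).
\bibitem[MM]{MM} G. Martin, V. Mayer, \emph{Rigidity in holomorphic and quasiregular dynamics}, Trans. Amer. Math. Soc. 355 (2003).
\bibitem[MT]{MT} I. Mashanova, V. Timorin, \emph{Captures, matings and regluings}, Ann. Fac. Sci. Toulouse 21 (2012).
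\bibitem[Mc]{Mc} C. McMullen, \emph{Complex Dynamics and Renormalization}, Princeton, 1994.
\bibitem[Mi]{Mi} J. Milnor, \emph{Local connectivity of Julia sets: expository lectures}, in The Mandelbrot Set, Theme and Variations, Cambridge, 2000.
\bibitem[N1]{N1} D. Ntalampekos, \emph{Metric definition of quasiconformality and exceptional sets}, Math. Ann. (2024); arXiv:2111.02918.
\bibitem[N2]{N2} D. Ntalampekos, \emph{CNED sets: countably negligible for extremal distances}, Selecta Math. (2024).
\bibitem[PR]{PR} F. Przytycki, S. Rohde, \emph{Rigidity of holomorphic Collet--Eckmann repellers}, Ark. Mat. 37 (1999).
\bibitem[Re1]{Re1} M. Rees, \emph{A partial description of parameter space of rational maps of degree two: Part I}, Acta Math. 168 (1992).
\bibitem[Re2]{Re2} M. Rees, \emph{Persistent Markov partitions for rational maps}, arXiv:1306.6166.
\bibitem[RL]{RL} J. Rivera-Letelier, \emph{A connecting lemma for rational maps satisfying a no-growth condition}, Ergodic Theory Dynam. Systems 27 (2007).
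\bibitem[Sh]{Sh} M. Shishikura, \emph{On a theorem of M. Rees for matings of polynomials}, in The Mandelbrot Set, Theme and Variations, Cambridge, 2000.
\bibitem[Sl]{Sl} Z. S\l odkowski, \emph{Holomorphic motions and polynomial hulls}, Proc. Amer. Math. Soc. 111 (1991).
\bibitem[So]{So} E. Ventilari Sodr\'e, \emph{Quadratic Hubbard trees, automata, and ray connections}, arXiv:2611.04190.
\bibitem[Tan]{Tan} Tan Lei, \emph{Matings of quadratic polynomials}, Ergodic Theory Dynam. Systems 12 (1992).
\bibitem[Ya]{Ya} J. Yang, \emph{Mating the basilica with a Siegel disk}, arXiv:1410.3175.
\end{thebibliography}

\end{document}
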